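\documentclass[leqno,11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\ric{ric}
\DeclareMathOperator\scal{scal}
\DeclareMathOperator\Rm{Rm}
\DeclareMathOperator\Id{Id}
\DeclareMathOperator\sech{sech}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

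\title{Einstein solvmanifolds as cusps of finite volume Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every rank one Einstein solvmanifold whose nilradical admits a lattice is the cusp of a complete Einstein manifold of finite volume. If the dimension is at least five and the nilradical is not abelian, the cross-section of the cusp can be any compact quotient of the nilradical, and the manifold can be chosen to have no other end. Our examples converge to Thompson's cohomogeneity one Einstein metrics, and have almost constant curvature away from the cusp.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns complete Riemannian manifolds \((M^n,g)\) satisfying
\begin{equation}\label{Eq:Einstein}
\ric(g)=-(n-1)g .
\end{equation}
By the solution of the Alekseevskii conjecture \cite{BL23}, the homogeneous solutions are solvmanifolds. Those of rank one correspond to \emph{nilsolitons}: simply connected nilpotent Lie groups \(\N\) with a left-invariant metric \(g_0\) whose Ricci operator differs from a derivation by a multiple of the identity \cite{Lau01}. After scaling \(g_0\), the solvmanifold is
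\[
\Ss=\R\times\N,\qquad g^S=ds^2+g_0(e^{2sD}\cdot,\cdot),
\]
where \(D>0\) is a multiple of that derivation. If \(\Gamma\le\N\) is a lattice, the end \(s\to-\infty\) of \(\Gamma\backslash\Ss\) has finite volume. We call it a \emph{cusp modelled on \(\Ss\)}.

The other end of \(\Gamma\backslash\Ss\) has infinite volume. Thompson \cite{Tho23} showed that it can be deformed to an asymptotically real hyperbolic end while keeping the cusp. This extends a four-dimensional example studied by Cort\'es and Saha \cite{CS22}. Further Einstein manifolds with one cusp and one large end appear in \cite{CRT21,LT25}.

It is natural to ask whether the large end can be removed altogether. That is, which Einstein solvmanifolds are cusps of Einstein manifolds of finite volume? Symmetric spaces are, because their isometry groups have non-uniform lattices. No other Einstein solvmanifold has a quotient of finite volume, since its isometry group is not unimodular \cite{BL25}. More generally, negative Einstein manifolds with a cocompact connected group of isometries are very rigid \cite{BL25,MW26}. Our main result is that cusps are subject to no such restriction.

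\begin{maintheorem}\label{Thm:A}
Let \((\N,g_0)\) be a non-abelian nilsoliton of dimension \(n-1\ge4\), and let \(\Gamma\le\N\) be a lattice. There is a complete Einstein manifold \((M^n,g)\) of finite volume with exactly one end, and this end is asymptotic to a cusp modelled on \(\Ss\). More precisely, after replacing \(\Gamma\) by its image under an automorphism of \(\N\), the end can be identified with \((-\infty,0]\times\Gamma\backslash\N\) in such a way that, for some \(\nu>0\),
\[
|\nabla^j(g-g^S)|=O(e^{\nu s})\qquad\text{for all }j\ge0 .
\]
\end{maintheorem}

The excluded cases are the real hyperbolic spaces and the complex hyperbolic plane. These have cusped quotients of finite volume. Hence every rank one Einstein solvmanifold whose nilradical has a lattice occurs as a cusp.

\begin{example}
Groups of Heisenberg type have lattices \cite{CrD02}, so every Damek--Ricci space is a cusp of a finite volume Einstein manifold. Every nilpotent Lie group of dimension at most six is a nilsoliton \cite{Lau02,Wil03}, so every non-toral nilmanifold of dimension \(4\), \(5\) or \(6\) is a cusp cross-section. The standard filiform groups are nilsolitons \cite{Lau02}. They give \(n\)-dimensional cusps whose fundamental group has nilpotency step \(n-2\), whereas the step is at most two in rank one locally symmetric spaces.
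\end{example}

The geometry of our examples is governed by Thompson's Einstein metric \(g^X\) on \(X=\R\times\Gamma\backslash\N\), which we recall in \S\ref{Sec:Setup}. Write \(X_T=\{s\le T\}\).

\begin{maintheorem}\label{Thm:B}
Let \(\N\) and \(\Gamma\) be as in Theorem~\ref{Thm:A}. After replacing \(\Gamma\) by its image under an automorphism, the following holds for every \(\eps>0\). The manifold \(M\) can be chosen to contain \(X_T\) for some \(T\ge1/\eps\), in such a way that:
\begin{enumerate}
\item \(|g-g^X|_{C^2}\le\eps\) on \(X_T\);
\item \(M\setminus X_T\) is relatively compact, and its sectional curvatures lie in \([-1-\eps,-1+\eps]\).
\end{enumerate}
In particular, \((X,g^X)\) is a pointed limit of Einstein manifolds of finite volume.
\end{maintheorem}

We do not treat solvmanifolds of higher rank, or nilmanifolds that carry no nilsoliton metric.

The closest earlier result without the Einstein condition is due to Ontaneda \cite{Ont20}. Building on the hyperbolization of Charney and Davis \cite{CD95}, he realised almost flat manifolds that bound as cusp cross-sections of negatively curved manifolds of finite volume. Gluing constructions of negative Einstein metrics include the Dehn fillings of Anderson and Bamler \cite{And06,Bam12}, and the metrics of Fine--Premoselli and Hamenst\"adt--J\"ackel on Gromov--Thurston manifolds \cite{GT87,FP20,HJ24}. We take from \cite{And06,Bam12} the treatment of deformations of a cusp that do not decay, and from \cite{FP20,HJ24} the use of \(L^2\) estimates when gluing in large arithmetic manifolds.

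Let us explain the main difficulty. An almost hyperbolic metric need not be close to an Einstein metric, because the linearised equation on \(\HH^n\) has bounded solutions. These come from changing the conformal structure at infinity. We can therefore only correct errors that are concentrated near sets of positive codimension. In particular, we cannot slowly deform the conformal structure of an entire end, as one does to obtain pinched curvature.

The construction has three steps. First, we attach hyperbolic handles of positive codimension to \(X\), until its conformal boundary is diffeomorphic to that of a convex cocompact hyperbolic manifold \(P\) with arithmetic holonomy. The two conformal structures are unrelated. Second, we use Nash's twists \cite{Nas54} to corrugate \(P\) in a hyperbolic space of large dimension, so that its conformal infinity becomes the one we need. We approximate the corrugation by a piecewise totally geodesic submanifold. We then add further sheets, indexed by a cube complex as in \cite{Sag95}, so that the pieces reassemble into complete totally geodesic subspaces. The key point is that the errors on each added sheet are concentrated near a hypersurface. Third, we close up these subspaces using subgroup separability \cite{BHW11}, and solve \eqref{Eq:Einstein}.

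The paper is organised as follows. In \S\ref{Sec:Setup} we introduce the class of approximate solutions that we use. In \S\ref{Sec:Cusp} we show that Thompson's metric is non-degenerate. The arithmetic input is in \S\ref{Sec:Closing}. The first two steps are carried out in \S\ref{Sec:Topology} and \S\ref{Sec:Conformal}, and Theorems~\ref{Thm:A} and~\ref{Thm:B} are proved in \S\ref{Sec:Existence}. Appendix~\ref{App} contains estimates used in \S\ref{Sec:Conformal}.

\section{Set up of the Gluing Problem}\label{Sec:Setup}

Throughout, \(n\ge5\) and \(\N\) is not abelian. We write \(A\asymp B\) if \(A/B\) is bounded above and below by positive constants. H\"older norms are taken on local universal covers.

\subsection{Thompson's metric}

By \cite[Theorem~4.1]{Tho23} and its proof, there is a complete \(\N\)-invariant solution \(g^X=ds^2+g_s\) of \eqref{Eq:Einstein} on \(\R\times\N\). Each \(g_s\) is a multiple of \(g_0(e^{2b(s)D}\cdot,\cdot)\) for some function \(b\). Let \(L\) be the shape operator of the orbits, and put \(w=\tr L\) and \(w_0=\tr D\). We use the following properties.
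\begin{enumerate}
\item[(X1)] \(L\ge c\Id\) for some \(c>0\).
\item[(X2)] \(g^X\) converges exponentially to \(g^S\) as \(s\to-\infty\). Within Thompson's Ansatz, the Einstein equation is a planar system for which \(g^S\) is a saddle. Its exponents satisfy \(\alpha_+>0\) and \(\alpha_++\alpha_-=-w_0\).
\item[(X3)] \(L=\Id+O(e^{-2s})\) as \(s\to\infty\), together with all derivatives.
\end{enumerate}
The convergence in (X3) is part of Thompson's theorem. The rate follows from the equation \(L'+wL=\Ric(g_s)+(n-1)\Id\), since \(w\to n-1>2\).

\subsection{Weights and models}

Fix
\[
\theta=\tfrac34,\qquad\beta=n-1-\theta,\qquad\text{so that}\qquad\beta>\theta\beta>\tfrac94,\quad\beta>n-2,\quad2\beta>n-1 .
\]
The \emph{Einstein operator} on symmetric \(2\)-tensors is \(\Delta_E=\nabla^*\nabla-2\mathring R\). In constant curvature \(-1\) we have \(2\mathring R\le2\). This motivates the following definition.

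\begin{definition}
A \emph{weight} is a positive, locally Lipschitz function \(\psi\) such that \(\sup|\nabla\log\psi|<n\), and \(\Delta\psi\le-\mu\psi\) weakly for some constant \(\mu>9/4\).
\end{definition}

Finite sums and minima of weights are weights. Since the inequalities are strict, a weight can absorb error terms that are sufficiently small relative to \(\psi\).

\begin{lemma}\label{Lem:Interp}
Let \(\psi_0,\psi_1\) be weights with \(\psi_0\asymp\psi_1\), and let \(r\) be a function with bounded gradient and Laplacian. Let \(\chi\) be a smooth step function of \((r-r_0)/\ell\). If \(\ell\) is large, then \(\psi_0^{1-\chi}\psi_1^{\chi}\) is a weight for every \(r_0\).
\begin{proof}
In terms of \(u=\log\psi\), the conditions read \(\sup|\nabla u|<n\) and \(\Delta u+|\nabla u|^2\le-\mu\). Both are convex, and the derivatives of \(\chi\) contribute \(O(1/\ell)\).
\end{proof}
\end{lemma}

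The \emph{defect} of a metric is the function \(e=|\Rm-\Rm_{-1}|+|\nabla\Rm|\), where \(\Rm_{-1}\) is the curvature tensor of constant curvature \(-1\). By (X3) we can fix \(T_0\), independent of \(\Gamma\), such that on \(\{s\ge T_0\}\subset X\)
\begin{equation}\label{Eq:T0}
2\mathring R\le\tfrac{17}{8},\qquad\tfrac14w^2+\tfrac12w'\ge3,\qquad e^{-bs}\text{ is a weight for }b\in[\tfrac7{10},\beta].
\end{equation}

\begin{definition}
An \emph{\(\eps\)-model} is a complete Riemannian \(n\)-manifold \(Z\), with finitely many components, together with a weight \(\psi\) on \(Z\setminus X_{T_0}\), such that:
\begin{enumerate}
\item \(Z\) contains an isometric copy of \(X_T\), for some \(T>\max(T_0,1/\eps)\);
\item \(\psi\) is a constant multiple of \(e^{-\theta s}\) on \(X_T\setminus X_{T_0}\);
\item \(\psi\le\eps\) everywhere, and \(e\le\psi\) outside \(X_T\).
\end{enumerate}
The model is \emph{regular} if, apart from the cusp, it is smoothly conformally compact and asymptotically hyperbolic, and \(\psi\asymp t^\theta\) for a boundary defining function \(t\).
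\end{definition}

Near the conformal boundary \(\partial Z\) of a regular model, \(t^\theta\) is a weight and \(e=O(t)\). Since \(\theta<1\), Lemma~\ref{Lem:Interp} lets us assume that \(\psi=t^\theta\) near \(\partial Z\), for any chosen \(t\).

\begin{lemma}\label{Lem:Infinity}
Let \(Z\) be a regular \(\eps\)-model with conformal infinity \([h]\), and let \(h'\) be sufficiently close to \(h\) in \(C^\infty\). Let \(g'\) be any smoothly conformally compact, asymptotically hyperbolic metric near \(\partial Z\) with conformal infinity \([h']\). Then \(Z\) carries a regular \(\eps\)-model which is isometric to \(g'\) near infinity.
\begin{proof}
Write the metric as \(t^{-2}(dt^2+h_t)\), with \(\psi=t^\theta\) near \(t=0\). On a thin collar, add to \(h_t\) a cut-off of \(h'-h\). The defect is still \(O(t)\), uniformly for \(h'\) near \(h\), and \(t^\theta\) is still a weight. Put \(g'\) in the same normal form. The two metrics now differ by \(O(t)\), so we can interpolate between them at a much smaller value of \(t\).
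\end{proof}
\end{lemma}

\section{Non-degeneracy of Thompson's Metric}\label{Sec:Cusp}

Let \(\cB h=\delta h+\frac12d\tr h\) be the Bianchi operator. At a solution of \eqref{Eq:Einstein}, the linearised Einstein equation is \(\frac12\Delta_Eh=\delta^*\cB h\). We also have
\begin{equation}\label{Eq:Bianchi}
\cB\Delta_E=\Box\cB,\qquad2\cB\delta^*=\Box,\qquad\text{where }\Box=\nabla^*\nabla+n-1 .
\end{equation}
We call a tensor \emph{invariant} if it is \(\N\)-invariant on the universal cover. In an invariant orthonormal frame parallel along \(\partial_s\), the operator \(\Delta_E\) acts on invariant tensors by
\[
h\longmapsto-h''-wh'+K(s)h ,
\]
with \(K(s)\) symmetric. For \(g^S\) this matrix is a constant \(K\), and \(K(s)\to K\) exponentially as \(s\to-\infty\). The operator \(\Box\) has the same form, with a matrix that is at least \(n-1\).

Let \(\mathfrak p\) be the space of trace-free \(g_0\)-symmetric derivations. Its elements commute with \(D\) and are orthogonal to \(D\). They define invariant tensors which are trace-free, divergence-free, and induced by automorphisms of \(\N\). Hence \(\Delta_E\) annihilates them, for both \(g^S\) and \(g^X\).

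\subsection{Invariant deformations}

Consider metrics \(u^2d\tau^2+e^{2\tau}\bar g(\tau)\), where \(\bar g\) is a curve of left-invariant metrics of fixed volume. The space of such metrics is a symmetric space of non-positive curvature, with \(|\bar g'|^2=\frac14\tr(\bar g^{-1}\bar g')^2\). The reduced Einstein--Hilbert Lagrangian is \(e^{(n-1)\tau}(A/u+Bu)\), where
\[
A=(n-1)(n-2)-|\bar g'|^2,\qquad B=(n-1)(n-2)+e^{-2\tau}\scal(\bar g).
\]
Along \(g^X\) and \(g^S\) we have \(A/u^2=B=w^2-|L|^2\), which is bounded away from zero by (X1). Eliminating \(u\) leaves the Lagrangian
\[
\mathcal L=2e^{(n-1)\tau}\sqrt{AB}.
\]

Vary \(\bar g\) along geodesics, with variation field \(k\), and denote derivatives along the variation by dots. Non-positive curvature gives \(\ddot A\le-2|\nabla_\tau k|^2\). The function \(-\scal\) is a quarter of the squared norm of the Lie bracket, so it is a sum of exponentials along each geodesic. Hence \(\ddot B\le0\), with equality only if \(k\) is a derivation. Since \(\sqrt{AB}\) is concave and increasing in \((A,B)\),
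\begin{equation}\label{Eq:Concave}
\ddot{\mathcal L}\le-c\,e^{(n-1)\tau}|\nabla_\tau k|^2 .
\end{equation}

Now let \(h\) be an invariant solution of the linearised Einstein equation that is bounded as \(s\to\infty\). Since \(w\ge c\), a Lie derivative along a multiple of \(\partial_s\) removes the trace of \(h\) along the orbits. The mixed components are removed by the left-invariant field \(-\int_s^\infty h(\partial_s,\cdot)^\sharp\), where the integral converges by (X1). Thus, modulo \(\delta^*V\) for an invariant \(1\)-form \(V\), the tensor \(h\) is given by a Jacobi field \(k\) of \(\mathcal L\). By (X1), \(V\) and \(k\) inherit the bounds \(O(e^{\alpha s})\), \(\alpha\le0\), satisfied by \(h\) and its derivatives at either end.

\begin{lemma}\label{Lem:Indicial}
We have \(K\ge0\) and \(\ker K=\mathfrak p\).
\begin{proof}
Let \(Kh_0=\kappa h_0\) with \(\kappa\le0\) and \(h_0\ne0\). Choose \(\alpha\in\C\setminus\{0\}\) with \(\alpha^2+w_0\alpha=\kappa\) and \(\operatorname{Re}\alpha\le0\). Then \(h=e^{\alpha s}h_0\) satisfies \(\Delta_Eh=0\) on \(\Ss\). The operator \(\Box\) annihilates no non-zero form \(e^{\alpha s}V_0\), so \(\cB h=0\) by \eqref{Eq:Bianchi}. For the same reason, the associated Jacobi field \(k=e^{\alpha s}k_0\) is not zero.

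For \(g^S\), the curve \(\bar g\) is a geodesic in the direction of the trace-free part \(D_0\) of \(D\), and the gradient of \(\scal\) is tangent to it. The Jacobi equation therefore splits along \(\R D_0\oplus D_0^\perp\). On \(\R D_0\) it is the linearisation of Thompson's system, whose exponents satisfy \(\alpha_\pm^2+w_0\alpha_\pm>0\) by (X2). On \(D_0^\perp\) we have \(\dot A=\dot B=0\), and the equation is \(k''+w_0k'=K'k\). Here \(K'\ge0\) is the sum of a curvature term and a positive multiple of the Hessian of \(-\scal\), so \(\ker K'\subset\mathfrak p\).

It follows that \(\kappa=0\), and that \(h_0\mapsto k_0\) embeds \(\ker K\) in \(\mathfrak p\). We already know that \(\mathfrak p\subset\ker K\).
\end{proof}
\end{lemma}

\subsection{The full operator}

Averaging the components of a tensor over \(\Gamma\backslash\N\) commutes with \(\Delta_E\). We write \(h=h^0+h^\perp\), where \(h^0\) is the average.

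\begin{prop}\label{Prop:Nondeg}
After replacing \(\Gamma\) by its image under \(e^{-\lambda D}\), with \(\lambda\) large, the following holds. If \(h\) is bounded on \(X\), is \(O(e^{-\theta s})\) as \(s\to\infty\), and satisfies \(\Delta_Eh=0\), then \(h=0\).
\begin{proof}
Kato's inequality gives \(\Delta|h|\ge-\frac{17}8|h|\) for \(s\ge T_0\). Compare \(|h|\) with \(Ce^{-\beta s}+\eta e^{-7s/10}\), and let \(\eta\to0\). This shows that \(h=O(e^{-\beta s})\). In particular, \(h\) and its derivatives lie in \(L^2\).

Hardy's inequality gives \(\int|\nabla_sh^\perp|^2\ge\int(\frac14w^2+\frac12w')|h^\perp|^2\). The first eigenvalue of \((\Gamma\backslash\N,g_s)\) tends to infinity with \(\lambda\), uniformly for \(s\le T_0\). On that region the curvature and the connection coefficients are bounded independently of \(\lambda\). Together with \eqref{Eq:T0}, this gives \(\int\langle\Delta_Eh^\perp,h^\perp\rangle\ge c\int|h^\perp|^2\) for large \(\lambda\). Hence \(h^\perp=0\).

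By \eqref{Eq:Bianchi} we have \(\cB h=0\), so \(h\) gives a Jacobi field \(k\) which is bounded and \(O(e^{-\beta s})\). The integral of \(\ddot{\mathcal L}\) over an interval equals boundary terms of size \(O(e^{(n-1)\tau}|k|(|k|+|\nabla_\tau k|))\). These tend to zero at both ends. By \eqref{Eq:Concave}, \(k\) is parallel, and so it vanishes. Thus \(h=\delta^*V\) with \(V\in L^2\) and \(\Box V=0\), which forces \(h=0\).
\end{proof}
\end{prop}

We fix such a lattice \(\Gamma\) from now on. Let \(\chi(s)\) be a cut-off function equal to \(1\) for \(s\le s_0\) and to \(0\) for \(s\ge s_0+1\).

\begin{lemma}\label{Lem:CuspEstimate}
There are \(\nu>0\), \(s_0<T_0-2\) and \(C\) with the following properties. If \(h\in L^2(X_{s_0+2})\) and \(\Delta_Eh\in e^{\nu s}C^{0,1/2}\), then \(h=\chi a+h_1\) with \(a\in\mathfrak p\) and
\[
|a|+\|h_1\|_{e^{\nu s}C^{2,1/2}(X_{s_0+1})}\le C\Big(\|\Delta_Eh\|_{e^{\nu s}C^{0,1/2}}+\sup_{|s-s_0|\le2}|h|\Big).
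\]
Moreover, \(\Delta_E\ge1/C\) on tensors compactly supported in \(X_{s_0}\).
\begin{proof}
By Lemma~\ref{Lem:Indicial}, the exponents of the limiting equation for \(h^0\) are either non-negative or at most \(-w_0\). The latter are excluded by \(h\in L^2\), and the exponent \(0\) belongs to \(\mathfrak p\). Choose \(\nu\) smaller than the positive exponents and the rate in (X2). The estimate for \(h^0\) then follows by variation of constants.

Let \(m(s)\) be the \(C^{2,1/2}\) norm of \(h^\perp\) over \([s-\frac12,s+\frac12]\). It grows at most exponentially, since \(h\in L^2\). The diameter of the orbits tends to zero as \(s\to-\infty\), and \(h^\perp\) has mean zero. The Schauder estimate therefore gives
\[
m(s)\le Ce^{\nu s}\|\Delta_Eh\|+\eta\sup_{|s'-s|\le1}m(s'),
\]
where \(\eta\to0\) as \(s_0\to-\infty\). Iterating proves the estimate for \(h^\perp\). The last claim follows from \(K\ge0\) and the Hardy and Poincar\'e inequalities used above.
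\end{proof}
\end{lemma}

\section{Closing up Totally Geodesic Submanifolds}\label{Sec:Closing}

We realise \(\HH^m\) using the form \(q=x_1^2+\dots+x_m^2-\sqrt2\,x_0^2\), which is anisotropic over \(\mathbb Q(\sqrt2)\). Let \(\G\) be the principal congruence subgroup of level \(3\) in \(\mathrm{SO}_0(q,\mathbb Z[\sqrt2])\). It is torsion-free.

A subspace \(\tilde F\subset\HH^m\) is \emph{rational} if its linear span is defined over \(\mathbb Q(\sqrt2)\). The elements of \(\G\) that fix the orthogonal complement of this span form a cocompact arithmetic lattice \(\G_{\tilde F}\) of simplest type on \(\tilde F\). A \emph{piece} is a quotient \(F=\Lambda\backslash\tilde F\) with \(\Lambda\le\G_{\tilde F}\) convex cocompact. We write \(\partial F\) for its conformal boundary. A \emph{core} of \(F\) is the complement of an open collar of \(\partial F\).

Bergeron, Haglund and Wise \cite{BHW11} proved that geometrically finite subgroups of arithmetic hyperbolic lattices of simplest type are separable. We use this in the following form.

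\begin{theorem}[\cite{BHW11}]\label{Thm:BHW}
Every compact subset of a piece \(F=\Lambda\backslash\tilde F\) embeds, under the covering map, in a closed manifold \(\hat F=\Lambda'\backslash\tilde F\) with \(\Lambda\le\Lambda'\le\G_{\tilde F}\).
\end{theorem}

A system of \emph{walls} in a piece \(U\) is a finite family of co-oriented, totally geodesic hypersurfaces. The components of their intersections, including the walls themselves, are called \emph{flats}. We require each flat to be a piece whose compactification is embedded in that of \(U\).

\begin{lemma}\label{Lem:Closing}
Let \(U\) be a piece with walls, in which all flats of dimension less than \(k\ge1\) are compact. For each non-compact \(k\)-flat \(F\), choose a sufficiently large core \(K_F\). Then the normal exponential maps embed the tubes
\begin{equation}\label{Eq:Tube}
(F\setminus K_F)\times\HH^{\dim U-k},\qquad\cosh^2\!\rho\;g_F+g_{\HH},
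\end{equation}
disjointly in \(U\). Here \(\rho\) is the distance from the origin in the second factor. Each tube meets only the flats that contain \(F\).

Replace each \(F\setminus K_F\) in \eqref{Eq:Tube} by \(\hat F\setminus K_F\), where \(\hat F\) contains a neighbourhood of \(K_F\). The result is a piece with walls in which all flats of dimension at most \(k\) are compact.
\begin{proof}
Since \(q\) is anisotropic, its restriction to any rational linear subspace is non-degenerate. So two flats with a common point at infinity meet in a flat containing that point. By hypothesis, \(\partial F\) is therefore disjoint from the boundary of any flat not containing \(F\). As \(K_F\) grows, the tube shrinks to \(\partial F\) in the compactification of \(U\). This proves the first part.

The normal holonomy of \(F\) is trivial. A flat containing \(F\) thus meets the tube in the product of \(F\setminus K_F\) with a subspace of the second factor, and this product extends over \(\hat F\setminus K_F\). The new manifold and its flats are hyperbolic and conformally compact. Their holonomy groups are generated by the old ones and by subgroups of the groups \(\G_{\tilde F}\), so they are pieces.
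\end{proof}
\end{lemma}

We call this operation \emph{closing the \(k\)-flats}. By Theorem~\ref{Thm:BHW}, it can be done without changing the tubes over any prescribed compact part of \(F\).

\section{Matching the Topology at Infinity}\label{Sec:Topology}

\begin{prop}\label{Prop:Topology}
For every \(\eps>0\) there is a regular \(\eps\)-model whose conformal boundary is diffeomorphic to that of a finite disjoint union of \(n\)-dimensional pieces.
\end{prop}

The analytic input is that handles of positive codimension can be attached at no cost.

\begin{lemma}\label{Lem:Handle}
Let \(Z\) be a regular \(\eps\)-model, and let \(F\) be a non-compact piece of dimension \(1\le k\le n-1\), with core \(K_F\). Suppose that \(\partial F\) is smoothly embedded in \(\partial Z\) with a framed normal bundle. If \(\hat F\) contains a sufficiently large compact part of \(F\), then the manifold obtained by attaching \((\hat F\setminus\operatorname{int}K_F)\times D^{n-k}\) along \(\partial F\times D^{n-k}\) carries a regular \(\eps\)-model. The metric is changed only near \(\partial F\).
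\begin{proof}
Near \(\partial F\) there are coordinates \((x,z,t)\in\partial F\times\R^{n-k}\times\R_+\), compatible with the framing, in which
\[
g=t^{-2}\big(dt^2+dz^2+h_1+O(|z|+t)\big),\qquad\psi=t^\theta .
\]
Here \(h_1\) is a metric on \(\partial F\), and the error has no \(dt\) components. Put \(e^{-r}=(|z|^2+t^2)^{1/2}\) and \(\cosh\rho=e^{-r}/t\). The leading term is then the tube metric
\begin{equation}\label{Eq:HandleTube}
\cosh^2\!\rho\,(dr^2+e^{2r}h_1)+g_{\HH^{n-k}} .
\end{equation}
We cut off the error at a large value of \(r\). The defect remains \(O(t)\).

On a tube over any \(k\)-dimensional base,
\begin{equation}\label{Eq:Cosh}
\Delta\cosh^{-b}\rho=-b\big((n-1-b)\tanh^2\rho+(n-k)\sech^2\rho\big)\cosh^{-b}\rho .
\end{equation}
On \eqref{Eq:HandleTube} we also have \(\Delta e^{-\theta r}=\theta(\theta+1-k)\sech^2\!\rho\;e^{-\theta r}\). It follows that, for small \(\eta>0\), both
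\[
\varphi=\cosh^{-\beta}\rho+\eta\cosh^{-\theta}\rho\qquad\text{and}\qquad e^{-\theta r}\varphi
\]
are weights. Note that \(e^{-\theta r}\varphi\asymp t^\theta\). Fix a very small \(c>0\). As \(r\) increases, we use Lemma~\ref{Lem:Interp} to pass from \(t^\theta\) to \(e^{-\theta r}\varphi\), then to \((e^{-\theta r}+c)\varphi\), and finally to \(c\varphi\). If this is done far enough out, the new weight is at most \(\eps\) and dominates the defect.

Beyond this point the weight does not depend on the base metric. Let \(h_2\) represent the conformal infinity of \(F\). Change \(h_1\) to \(h_2\) over an \(r\)-interval of length \(\ell\), and afterwards interpolate from \(dr^2+e^{2r}h_2\) to \(g_F\). The defect of the tube is \(O((\ell^{-1}+e^{-2r})\cosh^{-2}\rho)\), which is less than \(c\varphi\) if \(\ell\) is large and we start at large \(r\). The remaining end of the base is now an end of \(F\). We replace it by the corresponding part of \(\hat F\). The result is conformally compact, and \(\varphi\) is comparable to the power \(\theta\) of a defining function.
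\end{proof}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop:Topology}]
We follow the pattern of the Charney--Davis hyperbolization \cite{CD95}, choosing its faces one dimension at a time.

The nilmanifold \(\Gamma\backslash\N\) is parallelisable, so it bounds a compact smooth manifold \(Q\). Triangulate \(Q\) smoothly and cone off the boundary. The cubical subdivision of this complex is a subcomplex of a cube \([0,1]^p\). Let \(D_\tau\) be the cell dual to a face \(\tau\). It is a disc, except at the cone point, where we remove the apex and regard it as \((-\infty,0]\times\Gamma\backslash\N\).

We can take the \(D_\tau\) to be smooth manifolds with corners. Indeed, the coordinate functions that are non-constant on an open face have independent differentials along it, and this persists under mollification. So the level sets \(\{x_j=\frac12\}\) can be smoothed to hypersurfaces with normal crossings. Thickening them gives the usual decomposition into handles \(\tau\times D_\tau\).

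Next, take \(\HH^p\) with its coordinate hyperplanes as walls, and close the flats of dimensions \(1,\dots,n-1\) in turn. For \(J\subset\{1,\dots,p\}\) with \(|J|=k\le n\), let \(F_J\) be the corresponding \(k\)-flat once the flats of lower dimension have been closed. Each step attaches thickened copies of the next flats along their boundaries. By induction, the compactification of \(F_J\) is thus a regular neighbourhood of the union of its proper flats.

For \(k<n\), let \(W_J\) be \(\hat F_J\) cut open along its proper flats. This is a manifold with corners. Its faces are indexed by those of \([0,1]^J\), and each face parallel to \([0,1]^{J'}\) is a copy of \(W_{J'}\). After rounding corners, \(W_J\) is the complement in \(\hat F_J\) of the interior of a core of \(F_J\). In particular \(\partial W_J\cong\partial F_J\). The boundary \(\partial W_J\) and this identification do not depend on the choice of \(\hat F_J\), and they also make sense for \(k=n\).

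In the handle decomposition, replace each \(\tau\times D_\tau\) by \(W_J\times D_\tau\), where \(\tau\) is parallel to \([0,1]^J\). Let \(Z_k\) be the union of these blocks with \(\dim\tau\le k\). Then \(Z_k\) is obtained from \(Z_{k-1}\) by disjoint attachments as in Lemma~\ref{Lem:Handle}. The boundary of \(Z_{n-1}\) has one copy of \(\partial F_J\), \(|J|=n\), for each \(n\)-cube.

On \(Z_0\), we give the discs the hyperbolic metric and the weight \(c\cosh^{-\theta}\rho\). We give the remaining block the metric \(g^X\) and the weight \(ce^{-\theta s}\). By (X3) we may cut \(g^X\) off, far out, to a metric of the form \(ds^2+e^{2s}g_\infty\). For \(c\) small and \(T\) large, this is a regular \(\eps\)-model. We now apply Lemma~\ref{Lem:Handle} for \(k=1,\dots,n-1\). At step \(k\), we choose the manifolds \(\hat F_J\) large enough for all the handles of that step.
\end{proof}

\section{Matching the Conformal Structure}\label{Sec:Conformal}

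The aim of this section is the following.

\begin{prop}\label{Prop:Conformal}
For every \(\eps>0\) there is an \(\eps\)-model \(Z\) with the following property. Outside the cusp and a compact set, \(Z\) is isometric to the complement of a compact set in a finite disjoint union of \(n\)-dimensional pieces. There \(\psi\asymp e^{-\beta r}\), where \(r\) is the distance from the compact set.
\end{prop}

We start from the model of Proposition~\ref{Prop:Topology}. The pieces can be treated separately, so fix one of them, \(P=\Lambda\backslash\HH^n\). On \(Y=\partial P\), let \(h_0\) represent the conformal infinity of \(P\), and let \(h\) represent that of the model. Scale \(h\) so that \(h>h_0\).

\subsection{Corrugation}

As in \cite{Nas54}, we write \(h-h_0\) as a finite sum of terms \(a^2d\ell^2\). Each \(a\) is supported in a small ball of an upper half-space chart, and \(\ell\) is a linear function of unit length in that chart. Repeating each term \(\delta^{-2}\) times with amplitude \(\delta a\), we obtain
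\[
h=h_0+\sum_{u=1}^Ja_u^2\,d\ell_u^2,\qquad|a_u|\le C\delta .
\]

\begin{notation}
In this section and in Appendix~\ref{App}, the constants \(c\) and \(C\) are independent of \(\delta\) and \(J\). We first choose \(\delta\) small, then scales \(\rho_1\gg\dots\gg\rho_J\) successively small, and finally an integer \(I\) large. We write \(o(1)\) for quantities that these choices make arbitrarily small once \(\delta\) is fixed.
\end{notation}

Let \(\HH^{n+2u}\) be the hyperbolic space of \(\R^{n+1}\oplus\C^u\), with \(\Lambda\) acting trivially on \(\C^u\), and put \(m=n+2J\). In an upper half-space chart, the point \((y,t)\) is represented by the vector \(x=(1,y,|y|^2+t^2)\), for which \(q(x)=-t^2\). The expression \(r^2-|y-z|^2-t^2\) is a linear function of \(x\) of Lorentzian norm \(2r\). It is positive on the half-space over the ball \(B(z,r)\).

We construct \(\Lambda\)-invariant \(n\)-dimensional submanifolds \(\Sigma_u\subset\HH^{n+2u}\), starting from \(\Sigma_0=\HH^n\). In the projective model they are smooth up to infinity and transverse to it, away from the limit set. The boundary \(Y_u\) of \(\Sigma_u\) is parametrised by an equivariant map \(\iota_u\) into the light cone. We put \(h_u=\iota_u^*q\), choosing \(\iota_0\) to induce \(h_0\).

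Fix a smooth probability measure \(\mu\) supported in \([\frac12,1]\), and let \(\kappa(\sigma)=\int(r^2-\sigma)_+\,d\mu(r)\). With \(\rho=\rho_u\), and a function \(b\) to be chosen, set
\begin{equation}\label{Eq:f}
f_u(y,t)=\rho^{2-n}\int_{Y_{u-1}}b(z)\,e^{i\ell_u(z)/\rho}\,\kappa\Big(\frac{|y-z|^2+t^2}{\rho^2}\Big)\,dz .
\end{equation}
Extend \(f_u\) to be homogeneous of degree one in \(x\), and sum its \(\Lambda\)-translates. Let \(\Sigma_u\) consist of the timelike vectors \((x,f_u(x))\) with \(x\) in the cone over \(\Sigma_{u-1}\).

\begin{lemma}\label{Lem:Nash}
There is a choice of \(b\), with \(|b|\le C\delta\), such that
\[
\iota_u=\Big(\iota_{u-1}+O(\rho^2),\ \rho\,e^{i\ell_u/\rho}\big(a_u+O(\rho)\big)\Big),
\]
with errors measured in \(C^\infty(Y)\). Hence \(h_u\to h_{u-1}+a_u^2\,d\ell_u^2\) smoothly as \(\rho_u\to0\).
\begin{proof}
Near infinity, \(\Sigma_{u-1}\) is smoothly parametrised by \(y\in Y_{u-1}\) and \(t^2=\rho^2\tau\). Substituting \(z=\exp_y(\rho\zeta)\) in \eqref{Eq:f} shows that \(f_u=\rho\,e^{i\ell_u(y)/\rho}G(y,\tau,\rho)\) on \(\Sigma_{u-1}\). The function \(G\) is smooth up to \(\rho=0\), and
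\[
G(y,\tau,0)=b(y)\,\gamma(y,\tau),\qquad\gamma(y,\tau)=\int_{T_yY_{u-1}}\cos\big(d\ell_u(\zeta)\big)\,\kappa(|\zeta|^2+\tau)\,d\zeta .
\]
Since \(|d\ell_u|\le1+o(1)\), we have \(\gamma\ge c\) for \(\tau\le\frac18\). Let \(a\) be \(a_u\) multiplied by the conformal factor of the chart, and put \(b=a/\gamma(\cdot,a^2)\).

The boundary of \(\Sigma_u\) is given by \(\tau=|G|^2\). For small \(\delta\), this equation has a unique solution \(\tau=a^2+O(\rho)\), which is non-degenerate and smooth in \((y,\rho)\). This gives the formula for \(\iota_u\). The oscillating factor cancels in \(\iota_u^*q\).
\end{proof}
\end{lemma}

The induced metric on \(\Lambda\backslash\Sigma_J\) is asymptotically hyperbolic, with conformal infinity \([h_J]\). By Lemma~\ref{Lem:Infinity}, we may assume that our model agrees with \(\Lambda\backslash\Sigma_J\) near \(Y\). We may also assume that \(\psi=t^\theta\) there, where \(t\) is a defining function for \(\Lambda\backslash\HH^m\).

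\subsection{The sheets}

In \eqref{Eq:f}, replace the integral by a Riemann sum of mesh \(1/I\), and replace \(\mu\) by \(I\) equal masses at its quantiles. Then \(f_u\) becomes
\[
\sum_{H\in\cH_u}v_H\,(\xi_H)_+ ,\qquad v_H\in\C .
\]
Here \(\cH_u\) is a \(\Lambda\)-invariant family of half-spaces \(H=\{\xi_H>0\}\subset\HH^m\). Each \(\xi_H\) is a unit linear function that depends only on the coordinates in \(\R^{n+1}\oplus\C^{u-1}\). In the chart of stage \(u\) we have:
\begin{enumerate}
\item[(D1)] The half-spaces centred in a ball of radius \(\rho_u\) have total mass \(\sum|v_H|\le C\delta\).
\item[(D2)] For each centre, the radii lie in \([\rho_u/2,\rho_u]\). An interval of radii of length \(l\rho_u\) carries a fraction at most \(C(l+1/I)\) of the mass at that centre.
\end{enumerate}
By (D2), these piecewise linear functions and their differentials converge uniformly to \(f_u\) and \(df_u\) as \(I\to\infty\). After an arbitrarily small perturbation, the maps \(v_H\xi_H\) are defined over \(\mathbb Q(\sqrt2)\), and no two of the hyperplanes \(\partial H\) are equal or asymptotic. Let \(\cH=\bigcup\cH_u\). We say that \(H\) and \(H'\) \emph{cross} if their hyperplanes meet. Otherwise they are nested or disjoint.

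A \emph{state} is a finite set \(\omega\subset\cH\) of pairwise intersecting half-spaces, such that \(H\in\omega\) and \(H\subset H'\) imply \(H'\in\omega\). For example, \(\omega(x)=\{H:x\in H\}\) is a state. We say that \(H\) is \emph{adjacent} to \(\omega\) if the symmetric difference \(\omega\triangle\{H\}\) is a state. It is immediate that
\begin{equation}\label{Eq:Square}
\text{if \(H\) is adjacent to \(\omega\) and \(H'\) crosses \(H\), then \(H'\) is adjacent to both of \(\omega,\ \omega\triangle\{H\}\) or to neither.}
\end{equation}
The states are the vertices of Sageev's cube complex \cite{Sag95}. There are finitely many modulo \(\Lambda\).

Let \(x^{(u)}\) denote the \(u\)-th complex coordinate of \(x\). Each state defines a linear map
\[
E_\omega:\R^{m+1}\to\C^J,\qquad(E_\omega x)_u=x^{(u)}-\sum_{H\in\omega\cap\cH_u}v_H\xi_H(x).
\]
We put \(U_\omega=\HH^m\cap\ker E_\omega\). The next lemma is proved in Appendix~\ref{App}.

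\begin{lemma}\label{Lem:Estimates}
\begin{enumerate}
\item[(a)] The real rows of \(E_\omega\) have Lorentzian Gram matrix \(\Id+O(\delta^2)+o(1)\) in operator norm. In particular, \(U_\omega\) is a rational \(n\)-dimensional subspace.
\item[(b)] If \(H\) is adjacent to \(\omega\), then \(\partial H\) meets \(U_\omega\) at an angle of at least \(c\).
\item[(c)] For all \(x\in\HH^m\) and \(A\in\cH\),
\[
\sum_{H=A\text{ or }H\text{ crosses }A}|v_H|\,e^{-\beta d(x,\partial H)}\le C\delta,\qquad\sum_{d(x,\partial H)\le100}|v_H|\le C\delta .
\]
\item[(d)] The sum of \(|v_H|e^{-\beta d(x,\partial H)}\), over the members of \(\cH_u\) in one chart, is at most \(C'(t(x)+1/I)\). Here \(C'\) may depend on the scales, but not on \(I\).
\end{enumerate}
\end{lemma}

The \emph{walls} of \(U_\omega\) are its intersections with the hyperplanes adjacent to \(\omega\). Note that \(U_\omega\) and \(U_{\omega\triangle\{H\}}\) have the same wall in \(\partial H\). Take the disjoint union of all the \(U_\omega\), and cut each along its walls. For every wall, glue its two sides in \(U_\omega\) to the opposite sides in \(U_{\omega\triangle\{H\}}\). We call the components of the resulting space \emph{sheets}.

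\begin{lemma}\label{Lem:Sheets}
Each sheet is a complete, piecewise totally geodesic, immersed submanifold of \(\HH^m\). One of them is the \emph{main sheet}
\[
\Sigma=\{x\in\HH^m:E_{\omega(x)}x=0\}.
\]
For every other sheet there is an \(A\in\cH\) such that each half-space giving a wall of that sheet equals or crosses \(A\).
\begin{proof}
Let \(x\in U_\omega\), and let \(\mathcal T\) be the set of adjacent half-spaces with \(x\in\partial H\). These cross pairwise, so they can be switched independently by \eqref{Eq:Square}. Near \(x\), the glued space has one branch for each subset \(\mathcal T'\subset\mathcal T\). On that branch, \(H\in\mathcal T\) belongs to the state where \(\xi_H<0\) if \(H\in\mathcal T'\), and where \(\xi_H>0\) otherwise. The equations \(E_\omega x=0\) are triangular, so each branch is a piecewise linear graph over \(\R^{n+1}\).

For \(x\in U_\omega\) off the walls, let \(\sigma(\omega,x)\) be the set of adjacent half-spaces that belong to exactly one of \(\omega\) and \(\omega(x)\). Suppose that \(A\in\sigma(\omega,x)\), and that the chamber of \(x\) has a face in \(\partial H\), where \(H\ne A\). We claim that \(H\) crosses \(A\). Suppose not. If \(A\notin\omega\), then \(H\subset A\), so \(H\) neither belongs to \(\omega\) nor can be added to it. If \(A\in\omega\), then either \(H\) is disjoint from \(A\), with the same conclusion, or \(H\supset A\) and \(H\) cannot be removed. In each case \(H\) is not adjacent to \(\omega\), a contradiction.

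By the claim and \eqref{Eq:Square}, \(\sigma\) is constant on each sheet. If it is non-empty, any \(A\in\sigma\) has the required property.

Finally, suppose that \(\omega\ne\omega(x)\). Then a minimal element of \(\omega\setminus\omega(x)\) is adjacent to \(\omega\). If there is none, a maximal element of \(\omega(x)\setminus\omega\) is adjacent to \(\omega\). Hence \(\sigma\) is empty only on \(\Sigma\).
\end{proof}
\end{lemma}

We smooth the sheets by a local procedure that commutes with isometries. For \(y\) in a sheet, let \(\Pi_y\) be the \(q\)-orthogonal projection onto the complement of the span of the subspace \(U_\omega\) through \(y\). For \(x\in\HH^m\) near the sheet, average \(\Pi_y\) over the sheet against a fixed bump function of \(d(x,y)\) supported in \(d<1\). Let \(\Pi(x)\) be the spectral projection of this average for the eigenvalues near \(1\). The smoothed sheet is
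\[
\{x:\Pi(x)x=0\}.
\]

Let \(\vartheta(x)\) be the total mass of the walls of the sheet that pass within distance \(10\) of \(x\). By Lemma~\ref{Lem:Estimates}(c), \(\vartheta\le C\delta\). Crossing a wall changes \(E_\omega\) by \(v_H\xi_H\). So, by Lemma~\ref{Lem:Estimates}(a), \(\Pi\) is within \(C\vartheta\) of a constant projection in \(C^4\) near \(x\). All of these estimates are in operator norm, and so do not depend on \(m\). By the implicit function theorem, the smoothed sheet is locally a graph of \(C^4\) norm at most \(C\vartheta\) over a totally geodesic subspace. Its second fundamental form and its defect are thus at most \(C\vartheta\). Away from the walls, the sheet is unchanged. We identify each sheet with its smoothing by nearest point projection.

\subsection{Weights on the sheets}

A smoothed sheet is complete and almost totally geodesic, so it is simply connected with curvature close to \(-1\). Suppose that \(H\) gives one of its walls. On the sheet,
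\[
\nabla^2\xi_H=\xi_Hg+O(\delta)(1+|\xi_H|),
\]
and \(|\nabla\xi_H|\ge c\) near the wall by Lemma~\ref{Lem:Estimates}(b). By \eqref{Eq:Square}, \(H\) remains adjacent to the state as we move along the wall. So the nearby component of \(\{\xi_H=0\}\) is a complete hypersurface with second fundamental form \(O(\delta)\). Integrating the equation above along its normal geodesics shows that \(\xi_H\) has no other zeros.

Let \(d_H\) be the distance from this hypersurface within the sheet. Then \(d_H\ge d(\cdot,\partial H)\). By Riccati comparison and \eqref{Eq:Cosh} with \(k=n-1\), the function \(\cosh^{-\beta}d_H\) is a weight when \(\delta\) is small.

A sheet other than the main one has finitely many walls. On it we set
\begin{equation}\label{Eq:SheetWeight}
\psi=C_1\sum_{\text{walls}}|v_H|\cosh^{-\beta}d_H .
\end{equation}
This is a weight, and it dominates the defect for a suitable \(C_1\) independent of \(\delta\). By Lemmas~\ref{Lem:Sheets} and~\ref{Lem:Estimates}(c) we have \(\psi\le C\delta\). We choose \(\delta\) so that this is at most \(\eps\).

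On the main sheet the walls are too dense for this bound, and we keep only a neighbourhood of infinity. As \(I\to\infty\), the subspaces making up \(\Sigma\) converge uniformly to the tangent spaces of \(\Sigma_J\) in the projective model. They are therefore almost vertical where \(t\) is small. Also \(\vartheta\le C'(t+1/I)\), by Lemma~\ref{Lem:Estimates}(d).

Choose \(t_1\) small, and then \(I\) large. Over \(t_1\le t\le2t_1\), interpolate between \(\Sigma_J\) and the smoothing of \(\Sigma\). In our model, replace the end of \(\Lambda\backslash\Sigma_J\) by the resulting end. On \(\{t\le2t_1\}\), both \(t^\theta\) and \(t^\beta\) are weights. On \(\{t_1/4\le t\le2t_1\}\), the defect is \(O(t_1)\), which is less than \(t^\theta\). On the new end we set
\begin{equation}\label{Eq:MainWeight}
\psi=\min(t^\theta,C_2t^\beta)+C_1\zeta\sum_{H}|v_H|\,\chi_H\cosh^{-\beta}d_H .
\end{equation}
Here \(\zeta\) equals \(1\) for \(t\le t_1/2\) and vanishes for \(t\ge t_1\). The function \(\chi_H\) is a cut-off for the chart containing \(H\). It is smooth up to infinity, independent of \(I\), and equal to \(1\) near the closure of \(H\).

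By Lemma~\ref{Lem:Estimates}(d), the terms involving derivatives of \(\zeta\) are \(O(t_1)\). Those involving derivatives of \(\chi_H\) are \(O(t^\beta)\). For large \(C_2\), both are absorbed by the first term of \eqref{Eq:MainWeight}. So \(\psi\) is a weight with \(e\le\psi\le\eps\), and it equals \(t^\theta\) for \(t\ge t_1\).

Finally, we add to the model one copy of each of the other sheets modulo \(\Lambda\), as new components. This gives an \(\eps\)-model. By \eqref{Eq:SheetWeight} and \eqref{Eq:MainWeight},
\begin{equation}\label{Eq:Comparable}
\psi\asymp e^{-\beta d},
\end{equation}
where \(d\) is the distance from the union of the walls. For the main sheet we use here that \(d\le\log(1/t)+O(1)\). The constants in \eqref{Eq:Comparable} may depend on all our choices.

\subsection{Closing the walls}

\begin{proof}[Proof of Proposition~\ref{Prop:Conformal}]
Near its conformal infinity, our model is obtained by cutting, regluing and smoothing finitely many pieces with walls. These are \(P\) and the \(U_\omega\) with \(\omega\ne\emptyset\), taken modulo \(\Lambda\). By \eqref{Eq:Square}, the identifications of walls respect flats.

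We close the \(k\)-flats, for \(k=1,\dots,n-1\) in turn, using the same \(\hat F\) in all pieces that contain a given flat \(F\). Paired walls then remain isometric, so we can reglue and smooth as before. We must check that each step yields an \(\eps\)-model satisfying \eqref{Eq:Comparable}.

The tubes over \(F\setminus K_F\) reglue to a product \((F\setminus K_F)\times Z^\perp\). Since entire walls are glued, the factor \(Z^\perp\) is the same over every component of \(F\setminus K_F\). Away from \(K_F\), the smoothed metric is locally the restriction of a metric on \(\HH^k\times Z^\perp\) that is invariant under the isometries of \(\HH^k\). The functions \(e\) and \(d\) are invariant as well.

Consider all locally uniform limits on \(\HH^k\times Z^\perp\) of translates of \(\psi\), taken along sequences that diverge in \(F\). By \eqref{Eq:Comparable} and the gradient bound, they form a non-empty, compact, invariant family of weights. Its infimum \(\psi_\infty\) is an invariant weight, with \(e\le\psi_\infty\le\eps\) and \(\psi_\infty\asymp e^{-\beta d}\).

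Use Lemma~\ref{Lem:Interp} to pass from \(\psi\) to \(\psi_\infty\) over a compact part of \(F\). Choose \(\hat F\) to contain this part. Then \(\psi_\infty\) extends over the rest of the new tube, as required.

After the last step all walls are compact. Outside the cusp and a compact set, the model now coincides with the pieces, and \(d=r+O(1)\).
\end{proof}

\section{Existence of the Einstein Metrics}\label{Sec:Existence}

Let \((Z,g,\psi)\) be given by Proposition~\ref{Prop:Conformal}. For \(a\in\mathfrak p\), let \(g_a\) be the metric obtained by replacing \(g_s\) with \(g_s(e^{\chi a}\cdot,\cdot)\) in the cusp. Where \(\chi=1\), it is the pullback of \(g^X\) by an automorphism of \(\N\), and so it is Einstein there. Define
\[
\Phi(a,h)=\ric(g_a+h)+(n-1)(g_a+h)+\delta^*_{g_a+h}\cB_{g_a}h .
\]
If \(\Phi(a,h)=0\), where \(a\) and \(h\) are small and \(h\) decays at infinity, then \(g_a+h\) is Einstein. Indeed, by the Bianchi identity, \(V=\cB_{g_a}h\) satisfies \(\nabla^*\nabla V=\Ric V\). Since \(\Ric<0\), the maximum principle gives \(V=0\).

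Extend \(\psi\) to \(X_{T_0}\) by \(\psi(T_0)e^{\nu(s-T_0)}\). We use the norms
\[
\|(a,h)\|=\frac{|a|}{\psi(T_0)}+\sup\psi^{-1}|h|_{C^{2,1/2}},\qquad\|f\|=\sup\psi^{-1}|f|_{C^{0,1/2}} .
\]
Since \(\cB(\chi a)=0\), the derivative of \(\Phi\) at the origin differs by \(O(\eps)\) from
\[
\mathcal P(a,h)=\tfrac12\Delta_E(\chi a+h).
\]

\begin{prop}\label{Prop:Linear}
If \(\eps\) is small, then \(\mathcal P\) is invertible, and \(\|\mathcal P^{-1}\|\) is bounded by a constant depending only on \(X\).
\begin{proof}
Let \(k\in L^2\) satisfy \(\Delta_Ek=f\), with \(\|f\|<\infty\). Outside \(X_{T_0}\) we have
\[
-\Delta|k|-\tfrac{17}8|k|\le\|f\|\psi,\qquad-\Delta\psi-\tfrac{17}8\psi\ge\tfrac18\psi .
\]
The existence of \(\psi\) shows that the Dirichlet spectrum of this region lies in \([\frac94,\infty)\). Also \(\psi\in L^2\), because \(2\beta>n-1\). The weak maximum principle therefore gives
\[
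|k|\le\Big(8\|f\|+\sup_{s=T_0}|k|/\psi\Big)\psi\qquad\text{outside }X_{T_0}.
\]
By the Schauder estimates and Lemma~\ref{Lem:CuspEstimate}, \(k=\chi a+h\) with
\begin{equation}\label{Eq:Apriori}
\|(a,h)\|\le C\Big(\|f\|+\psi(T_0)^{-1}\sup_{s_0-2\le s\le T_0+2}|k|\Big).
\end{equation}
The constant \(C\) depends only on \(X\).

Suppose that the last term cannot be dropped, after enlarging \(C\), along a sequence of models with \(\eps\to0\). Normalise \(\|(a,h)\|=1\), so that \(\|f\|\to0\). Since \(T\to\infty\), the tensors \(k/\psi(T_0)\) subconverge to a non-zero element of the kernel of \(\Delta_E\) on \(X\). It is bounded, and \(O(e^{-\theta s})\) as \(s\to\infty\). This contradicts Proposition~\ref{Prop:Nondeg}.

In particular, \(\Delta_E\) has no \(L^2\) kernel on \(Z\). It is self-adjoint, and uniformly positive outside a compact set. Hence it is invertible on \(L^2\), and \eqref{Eq:Apriori} shows that \(\mathcal P\) is surjective.
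\end{proof}
\end{prop}

We have \(\|\Phi(0,0)\|\le C\), because \(e\le\psi\). On bounded sets \(\Phi-\mathcal P\) has Lipschitz constant \(O(\eps)\), because \(\psi\le\eps\). For small \(\eps\), the contraction mapping theorem therefore gives \((a_0,h_0)\) with
\[
\Phi(a_0,h_0)=0,\qquad\|(a_0,h_0)\|\le C .
\]
Moreover, \(d\Phi(a_0,h_0)\) is invertible. It remains to close the ends of infinite volume. From now on \(Z\) is fixed, and constants may depend on it.

\begin{proof}[Proof of Theorems~\ref{Thm:A} and~\ref{Thm:B}]
Apply Theorem~\ref{Thm:BHW} to each of the pieces in Proposition~\ref{Prop:Conformal}. For every large \(R\), this lets us replace \(\{r\ge R+2\}\subset Z\) by a compact hyperbolic manifold with boundary. The resulting manifold \(M_R\) is complete, has finite volume, and has exactly one end. Outside the cusp, its injectivity radius is bounded below independently of \(R\), since the new parts lie in covers of fixed closed manifolds.

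On \(M_R\) we keep the H\"older norms above in the cusp, and use unweighted ones elsewhere. To these we add the \(H^2\) norm of \(h\) and the \(L^2\) norm of \(f\), respectively. In these norms, the second derivative of \(\Phi\) is bounded independently of \(R\).

Let \(h_R\) be obtained by cutting off \(h_0\) over \(R\le r\le R+1\). Then \(\Phi(a_0,h_R)\) is supported in that region, where it has size \(O(e^{-\beta R})\). The volume of the region is \(O(e^{(n-1)R})\). Since \(2\beta>n-1\), the norm of \(\Phi(a_0,h_R)\) tends to zero.

We claim that \(\mathcal P_R=d\Phi(a_0,h_R)\) has a uniformly bounded inverse for large \(R\). On hyperbolic manifolds, Koiso's formula \cite{Koi78} gives
\[
\int\langle\Delta_Eh,h\rangle\ge(n-2)\int|h|^2
\]
for compactly supported \(h\). The operator \(\mathcal P_R\) differs from \(\mathcal P\) by \(O(e^{-\beta r})\) in the hyperbolic region, and by \(O(\eps)\) in the cusp. Combining these facts with local elliptic estimates and Lemma~\ref{Lem:CuspEstimate}, we obtain
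\begin{equation}\label{Eq:Apriori2}
\|(a,h)\|\le C\Big(\|\mathcal P_R(a,h)\|+\sup_{\mathcal K}|\chi a+h|\Big).
\end{equation}
The constant \(C\) and the compact set \(\mathcal K\subset Z\) do not depend on \(R\). The same estimate holds along the segment from \(\mathcal P\) to \(\mathcal P_R\). By self-adjointness \(\mathcal P\) has index zero, and hence so does \(\mathcal P_R\).

If the claim failed, \eqref{Eq:Apriori2} would produce, as \(R\to\infty\), a non-zero \((a,h)\) on \(Z\) annihilated by \(d\Phi(a_0,h_0)\). It would be bounded in \(C^{2,1/2}\), square integrable, and have the prescribed decay in the cusp. Then \(\mathcal P(a,h)=O(\psi)\), so \(h=O(\psi)\) by \eqref{Eq:Apriori}. This contradicts the invertibility of \(d\Phi(a_0,h_0)\), and proves the claim.

The inverse function theorem now gives a zero \((a,h)\) of \(\Phi\) on \(M_R\), whose distance from \((a_0,h_R)\) tends to zero as \(R\to\infty\). Let \(M\) be the component of \(M_R\) containing the cusp, with the metric \(g_a+h\). This is a complete Einstein manifold of finite volume with one end.

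In the cusp, the metric differs by \(O(e^{\nu s})\) from the pullback of \(g^X\) under an automorphism of \(\N\). Elliptic regularity gives the same bound for all derivatives. Together with (X2), this proves Theorem~\ref{Thm:A}.

For large \(R\), the metric \(g_a+h\) is within \(C\eps\) of \(g\) in \(C^2\), where \(C\) depends only on \(X\). Since \(g=g^X\) on \(X_T\), and \(g\) has defect at most \(\eps\) elsewhere, Theorem~\ref{Thm:B} follows.
\end{proof}

\appendix

\section{Estimates for the Sheets}\label{App}

We prove Lemma~\ref{Lem:Estimates}. Modulo \(\Lambda\) there are finitely many charts. Their number does not depend on \(\delta\), and their transition maps have bounded distortion. We will use two observations.

First, let \(s<u\) and \(B\in\cH_u\). By (D2), the members of \(\cH_s\) that cross \(B\) have total mass at most
\begin{equation}\label{Eq:Ambiguous}
C\delta\,(\rho_u/\rho_s+1/I).
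\end{equation}

Second, let \(A\in\cH_s\). By Lemma~\ref{Lem:Nash}, the zero set of \(\xi_A\circ\iota_s\) is \(C^1\)-close, at scale \(\rho_s\), to a round sphere in \((Y,h_{s-1})\). Near this set, the gradient of \(\xi_A\circ\iota_s\) is at least \(c\). For \(u>s\), the same lemma shows that \(\xi_A\circ\iota_{u-1}\) is arbitrarily \(C^1\)-close to \(\xi_A\circ\iota_s\). Also \(ch_0\le h_{u-1}\le Ch_0\). Hence:
\begin{enumerate}
\item[(T)] The sphere at infinity of \(\partial A\) meets \(Y_{u-1}\) at angles of at least \(c\). For \(\varrho\ge\rho_u\), consider the centres of those members of \(\cH_u\) that cross \(A\). The ones lying in any ball of radius \(\varrho\) can be covered by \(C(\varrho/\rho_u)^{n-2}\) balls of radius \(\rho_u\).
\end{enumerate}
The covering statement also holds, trivially, for \(u=s\).

\begin{lemma}\label{Lem:Tangent}
Suppose that \(B\in\cH_u\), with centre \(z\), belongs to \(\omega\) or is adjacent to \(\omega\). Let \(U'\subset\HH^{n+2u-2}\) be the subspace defined by the first \(u-1\) components of \(E_\omega\). After dilating by \(1/\rho_u\) about \(z\), the subspace \(U'\) is \(o(1)\)-close to the vertical plane over \(T_zY_{u-1}\).
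\begin{proof}
Let \(\hat z\) be the null vector of \(z\), and let \(s<u\). A member of \(\cH_s\) that does not cross \(B\) lies in \(\omega\) exactly when it contains \(B\). Those that cross \(B\) satisfy \(\xi_H(\hat z)=O(\rho_u)\), and their mass is bounded by \eqref{Eq:Ambiguous}.

Thus, up to errors that vanish as \(I\to\infty\), the equations of \(U'\) are within \(O(\rho_u)\) of those of the tangent space to \(\Sigma_{u-1}\) at \(\hat z\). Their values at \(\hat z\) are \(O(\rho_u^2)\). The constants depend only on the earlier stages. So the sphere at infinity of \(U'\) has bounded curvature, passes within \(O(\rho_u^2)\) of \(z\), and makes an angle \(O(\rho_u)\) with \(T_zY_{u-1}\).
\end{proof}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem:Estimates}]
(a) The members of \(\omega\cap\cH_u\) intersect pairwise. So their total mass is at most \(C\delta\) by (D1), and their unit normals have bounded inner products. The \(u\)-th diagonal block of the Gram matrix is therefore \(\Id+O(\delta^2)\).

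The rows with index \(s<u\) are normal to \(U'\), and do not involve \(x^{(u)}\). The members of \(\omega\cap\cH_u\) are centred on \(Y_{u-1}\). By Lemma~\ref{Lem:Tangent}, their hyperplanes are orthogonal to \(U'\) up to \(o(1)\). Hence the off-diagonal blocks are \(o(1)\).

(b) Let \(u\) be the largest index for which \(\omega\cup\{H\}\) meets \(\cH_u\). Let \(B\) lie in this intersection, taking \(B=H\) if possible, and let \(z\) be its centre. By Lemma~\ref{Lem:Tangent} and (D1), \(U_\omega\) is \((C\delta+o(1))\)-close, at scale \(\rho_u\), to the vertical plane over \(T_zY_{u-1}\).

If \(B=H\), then \(\partial H\) is orthogonal to that plane. Otherwise \(B\in\omega\) is smaller than \(H\), and adjacency forces \(H\) to cross \(B\). The claim then follows from (T).

(c) and (d) Let \(x=(y,t)\), and let \(H\) have centre \(z\) and radius \(r\). Then
\[
\sinh d(x,\partial H)=\frac{\big||y-z|^2+t^2-r^2\big|}{2rt}.
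\]
Group the members of \(\cH_u\) into \emph{blocks}, each having its centres in a ball of radius \(\rho=\rho_u\). Put \(\varrho=|y-z|+t\), where \(z\) is a centre of the block.

By (D1), a block with \(\varrho\ge10\rho\) contributes at most \(C\delta(\rho t/\varrho^2)^\beta\) to \(\sum|v_H|e^{-\beta d(x,\partial H)}\). There are boundedly many blocks with \(\varrho\le10\rho\). Summing over the radii with (D2), each of these contributes at most \(C\delta(t/\rho+1/I)\). This proves (d). It also proves the second inequality in (c), since that involves only blocks with \(\varrho\le C\rho\), and the scales are lacunary.

Now let \(A\in\cH_s\). By \eqref{Eq:Ambiguous}, the stages \(u<s\) contribute \(o(1)\) to the first sum in (c). For \(u\ge s\), we sum over dyadic values of \(\varrho\ge\max(t,\rho)\) using (T). Since \(\beta-(n-2)=\frac14\), stage \(u\) contributes at most
\[
C\delta\Big(\min\big(t/\rho_u,\ \rho_u/t\big)^{1/4}+1/I\Big).
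\]
The scales are lacunary and \(I\ge J\), so the sum over \(u\) is at most \(C\delta\).
\end{proof}

\end{document}
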